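\documentclass[11pt]{article}

\usepackage{cite}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\ed}{\mathrm{ed}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\seq}{\mathrm{seq}}
\newcommand{\pad}{\mathrm{pad}}
\newcommand{\PSPACE}{\textsf{PSPACE}}
\newcommand{\ta}{\mathtt{a}}
\newcommand{\tb}{\mathtt{b}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand{\qed}{\hfill\ensuremath{\Box}\medskip}
\newenvironment{proof}{\noindent\emph{Proof. }}{\qed}

\title{Approximating the Edit Distance of Compressed Strings is PSPACE-Hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent We study the edit distance of two strings of length $N$ that are given by grammars of total size $n$. Surrogates such as the q-gram distance can be computed directly from the grammars, and one would like to know whether any efficiently computable surrogate tracks the true distance. We show that none does unless $\textsf{P}=\PSPACE$. For every $\varepsilon>0$ it is \PSPACE-hard to approximate the edit distance within a factor $2^{(\log N)^{1/2-\varepsilon}}$, or within a factor $2^{n^{1/3-\varepsilon}}$, even for binary strings. In particular, the exact problem is \PSPACE-complete. We also prove that testing whether one compressed binary string is a subsequence of another is \PSPACE-complete, which determines the complexity of a problem posed by Lifshits and Lohrey in 2006. The main proof introduces linear games, a succinct optimization problem whose gap can be raised to the $k$th power at a cost polynomial in $k$, and stores the variables of a game in the offset of an alignment.
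\end{abstract}

\section{Introduction}

The edit distance $\ed(X,Y)$ of two strings is the least number of insertions, deletions, and substitutions that turn $X$ into $Y$. We consider the problem of estimating it when $X$ and $Y$ have length at most $N$ and are compressed by context-free grammars with $n$ production rules in total. Since $N$ can be exponential in $n$, polynomial time means time polynomial in $n$. Numbers are written in binary and logarithms are to base 2.

Comparing strings without decompressing them is a basic goal of compressed string processing, and it is one of the motivations for computing q-gram profiles from grammars. Goto et al.~\cite{goto11,goto12} compute the profile in $O(qn)$ time, and Bille, Cording, and G{\o}rtz~\cite{bille} reduce the working space. The profiles of two strings give their q-gram distance, which is at most $2q\cdot\ed(X,Y)$ and is therefore used as a filter in approximate matching~\cite{ukkonen}. A filter of this kind never rejects a close pair, but it may accept a distant one. For uncompressed strings there are fast filters with a guarantee in both directions, since the edit distance can be approximated within a constant factor in $O(N^{1+\varepsilon})$ time~\cite{an}. The question we address is whether compressed strings have such a filter that runs in polynomial time.

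The known algorithms all have a polynomial dependence on $N$. Following Hermelin et al.~\cite{hermelin}, Gawrychowski~\cite{gawrychowski} computes the exact distance in $O(nN\sqrt{\log(N/n)})$ time. Ganesh et al.~\cite{ganesh} compute a $(1+\varepsilon)$-approximation in $\tilde O(\sqrt{nN})$ time for fixed $\varepsilon$. The known lower bounds concern exact answers. Lifshits~\cite{lifshits} showed that the Hamming distance is $\#\textsf{P}$-complete, and Abboud et al.~\cite{abboud} proved fine-grained bounds for longest common subsequence and related problems. Lifshits and Lohrey~\cite{ll} studied the special case of deciding whether one compressed string is a subsequence of another. They showed that it is in \PSPACE{} and hard for $\Theta_2^p$. Lohrey~\cite{leaf} raised the lower bound to \textsf{PP} and left the precise complexity open; see also the survey~\cite{survey}. To our knowledge, this is also the best classification known for edit distance, and not even a polynomial-time approximation scheme has been ruled out.

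We give a deterministic polynomial-time reduction that proves the following.

\begin{theorem}\label{thm:main}
Let $\varepsilon>0$ be fixed. Given an integer $K\ge 1$ and grammars of total size $n$ for two binary strings $X$ and $Y$ of length $N$, it is \PSPACE-hard to distinguish between
$$
\ed(X,Y)\le K \qquad\text{and}\qquad \ed(X,Y)> K\cdot\max\left\{2^{(\log N)^{1/2-\varepsilon}},\,2^{n^{1/3-\varepsilon}}\right\}.
$$
\end{theorem}
Thus, unless $\textsf{P}=\PSPACE$, no polynomial-time computation on the grammars, with q-gram profiles or by any other means, estimates the edit distance within a factor polynomial in the input size. The same holds for randomized algorithms unless $\textsf{BPP}=\PSPACE$. Forbidding substitutions changes the distance by a factor of at most 2, so the theorem also covers the distance with insertions and deletions only. We do not know whether the exponents $1/2$ and $1/3$ are optimal.

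A second, independent reduction settles the subsequence problem.

\begin{theorem}\label{thm:subseq}
Given grammars for two binary strings $P$ and $T$, it is \PSPACE-complete to decide whether $P$ is a subsequence of $T$. The decision versions of edit distance and longest common subsequence are \PSPACE-complete as well.
\end{theorem}

Theorem~\ref{thm:subseq} by itself gives no gap, since $P$ may fail to be a subsequence by one character in exponentially many. To obtain a gap we regard the offset between the two strings in an alignment as a memory. Its digits are variables, and a high digit is expensive to change. A suitable pair of blocks matches well exactly when the digits satisfy a given linear equation modulo 2. This lets an alignment play a game in which it commits to variables and pays for violated equations. The restriction to linear equations is what permits amplification: a game can be switched on and off by one variable, so it can be called as a subroutine from another game. A grammar stores the subroutine only once, and the gap grows exponentially in the depth of the calls.

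Several ingredients have precedents. Condon et al.~\cite{condon} derived hardness of approximation from $\textsf{IP}=\PSPACE$, and Chen et al.~\cite{chen} did so for closest-pair versions of longest common subsequence on uncompressed strings. Our amplification is a succinct, alternating version of the self-composition that Arora et al.~\cite{abss} used for the nearest codeword problem. Shifts at many scales appear in the communication and query lower bounds for edit distance of~\cite{ak,ako}. The proof of Theorem~\ref{thm:subseq} combines subset sums, as used in~\cite{ll,leaf}, with the evaluation of formulas by order-preserving maps, an idea that we know from Barrington et al.~\cite{blms}.

\section{Preliminaries and Notation}

\subsection{Strings and Alignments}
Positions are numbered from 0. The complement of a binary string $x$ is $\overline{x}$. An \emph{alignment} of $X$ and $Y$ is an order-preserving partial matching between their positions. Its cost is the number of unaligned positions in both strings plus the number of aligned pairs with different characters. The edit distance is the least cost of an alignment. A position is \emph{matched} if it is aligned with an equal character.

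\subsection{Straight Line Programs}
A straight line program (SLP) is a grammar with rules of the form $A\to BC$ or $A\to a$ that derives exactly one string. Its size is its number of rules. Given a variable that derives $w$, repeated squaring gives a variable for $w^r$ with $O(\log(r+1))$ new rules. Replacing every character by a string with a known SLP adds only the sizes of those SLPs.

Any one character of the derived string can be found in polynomial time by descending from the start symbol. A nondeterministic machine can therefore guess an alignment from left to right while storing only two positions and a counter. By Savitch's theorem, all problems in Theorem~\ref{thm:subseq} are in \PSPACE.

\subsection{Interactive Proofs}
We use $\textsf{IP}=\PSPACE$ in its standard form with public coins and perfect completeness. Messages are split into single bits by inserting dummy moves.

\begin{lemma}[Shamir~\cite{shamir}, building on Lund et al.~\cite{lfkn}]\label{lem:ip}
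For every language in \PSPACE{} there is a polynomial-time algorithm that maps an input to a circuit $C(a_1,r_1,\ldots,a_m,r_m)$ of NAND gates such that
$$
\max_{a_1}\ \mathop{\mathbb{E}}_{r_1}\ \cdots\ \max_{a_m}\ \mathop{\mathbb{E}}_{r_m}\ C(a_1,r_1,\ldots,a_m,r_m)
$$
equals $1$ if the input is in the language, and is at most $1/2$ otherwise. Here all variables are bits and each $r_i$ is uniform.
\end{lemma}
We refer to the two cases as the \emph{yes case} and the \emph{no case}.

\section{Key Concepts}

\subsection{Linear Games}
Let $z_1,\ldots,z_d$ be variables over $\mathbb{F}_2$. A \emph{game of level $0$} is an equation $\sum_{j\in S}z_j=b$. Its value under an assignment is 0 if it is satisfied and 1 if it is violated. For $1\le j\le d$, a \emph{game of level $j$} is a nonempty list $G=(G_1,\ldots,G_r)$ of games of level $j-1$, with repetitions allowed. Its value is
$$
\val(G;z_{j+1},\ldots,z_d)=\min_{z_j}\ \sum_{i=1}^{r}\val(G_i;z_j,\ldots,z_d).
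$$
We write this game as $\min_{z_j}(G_1+\cdots+G_r)$. A game of level $d$ has no free variables, and its value is a number $\val(G)$.

The \emph{weight} $W(G)$ is 1 for an equation and $\sum_i W(G_i)$ for a list. It counts the leaves when $G$ is unfolded into a tree, and it bounds the value from above. A game is stored as a directed acyclic graph in which each list entry is a pointer together with a multiplicity in binary. The weight may thus be exponential in the size of the description.

\subsection{Schedules}\label{sec:schedules}
We next replace the nested minima by a single pass over a sequence of equations. Fix a game $G$ of level $d\ge1$ and put
$$
W=W(G),\qquad R=8dW^2,\qquad L=R^d,\qquad \Delta_j=R^{j-1}\quad(1\le j\le d).
$$
For an equation $e$ let $\seq(e)=e$, and for a list let
$$
\seq\big((G_1,\ldots,G_r)\big)=\big(\seq(G_1)\cdots\seq(G_r)\big)^R .
$$
We call the $R$ repetitions \emph{rounds}. The sequence $\seq(G)=e_1e_2\cdots e_{WL}$ has $WL$ equations.

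A \emph{schedule} chooses an assignment $z(t)\in\mathbb{F}_2^d$ for each $t=1,\ldots,WL$. It has a \emph{violation} at $t$ if $z(t)$ violates $e_t$, and a \emph{flip} of $z_j$ at $t$ if $z_j(t)\ne z_j(t+1)$. Each violation costs 1 and each flip of $z_j$ costs $W\Delta_j$. The point of this price is that a flip costs as much as a whole round of level $j$ can cost in violations, but far less than $R$ such rounds.

\begin{lemma}\label{lem:schedlow}
Every schedule has cost at least $L\cdot\val(G)$.
\end{lemma}
\begin{proof}
We prove a claim by induction on $j$. Consider a copy of $\seq(G')$, where $G'$ is a subgame of level $j$, and suppose that $z_{j+1},\ldots,z_d$ are constant on this copy. The claim is that the violations and flips inside the copy cost at least $R^jv$, where $v=\val(G';z_{j+1},\ldots,z_d)$. This is immediate for $j=0$.

For $j\ge1$, consider one of the $R$ rounds. If $z_j$ flips inside the round, the round costs at least $W\Delta_j\ge R^{j-1}v$. Otherwise $z_j$ is constant on it, and the induction hypothesis applies to each member $G'_i$ of the list. The round then costs at least $R^{j-1}\sum_i\val(G'_i;z_j,\ldots,z_d)\ge R^{j-1}v$. Summing over the rounds proves the claim, and the case $j=d$ is the lemma.
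\end{proof}

\begin{lemma}\label{lem:schedup}
There is a schedule with $L\cdot\val(G)$ violations in which $z_j$ flips at most $2WR^{d-j}$ times for each $j$. The bound on flips remains valid if the all-zero assignment is added before and after the schedule.
\end{lemma}
\begin{proof}
Proceed from level $d$ downwards. On each copy of $\seq(G')$ with $G'$ of level $j$, keep $z_j$ constant at a value that attains the minimum in the definition of $\val(G';z_{j+1},\ldots,z_d)$. By induction the copy has $R^j\val(G';z_{j+1},\ldots,z_d)$ violations. The unfolded game has at most $W$ nodes of level $j$, and each gives $R^{d-j}$ copies. The variable $z_j$ flips only at the two ends of such a copy.
\end{proof}

\subsection{Shifts as Assignments}
For integers $u$ and $s$, define an assignment $\zeta(u,s)\in\mathbb{F}_2^d$ by
$$
\zeta_j(u,s)=\left\lfloor\frac{u+s}{\Delta_j}\right\rfloor-\left\lfloor\frac{u}{\Delta_j}\right\rfloor \bmod 2 .
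$$
When $u$ is random, this rounds an arbitrary shift $s$ to an assignment. The rounding is stable, and it recovers the digits of a shift that has digits 0 and 1 in base $R$.

\begin{lemma}\label{lem:round}
Let $u$ be uniform in $\{0,\ldots,L-1\}$.
\begin{enumerate}
\item[(a)] For all integers $s,s'$ and all $j$, $\Pr[\zeta_j(u,s)\ne\zeta_j(u,s')]\le|s-s'|/\Delta_j$.
\item[(b)] If $s=\sum_j z_j\Delta_j$ with $z\in\{0,1\}^d$, then $s\le 2L/R$ and $\Pr[\zeta(u,s)\ne z]\le 2d/R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\Delta_j$ divides $L$, the residue of $u$ modulo $\Delta_j$ is uniform. Assume $s\le s'$. The floors of $(u+s)/\Delta_j$ and $(u+s')/\Delta_j$ differ only if one of the $s'-s$ integers in $(u+s,u+s']$ is a multiple of $\Delta_j$. This proves (a).

For (b), we have $s\le2\Delta_d=2L/R$. Fix $j$ and let $s_j=\sum_{i\ge j}z_i\Delta_i$. Then $s_j/\Delta_j$ is an integer congruent to $z_j$ modulo 2, because $R$ is even. Hence $\zeta_j(u,s_j)=z_j$ for all $u$. Moreover $s-s_j\le2\Delta_j/R$, so (a) gives $\Pr[\zeta_j(u,s)\ne z_j]\le2/R$. A union bound over $j$ completes the proof.
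\end{proof}

We now turn an equation $e$, say $\sum_{j\in S}z_j=b$, into two binary strings of length $2L$. Let
$$
\phi_S(u)=\sum_{j\in S}\lfloor u/\Delta_j\rfloor\bmod 2,\qquad F_S=\phi_S(0)\,\phi_S(1)\cdots\phi_S(L-1).
$$
Put $x_e=F_S\overline{F_S}$. Put $y_e=F_S\overline{F_S}$ if $b=0$, and $y_e=\overline{F_S}F_S$ if $b=1$.

\begin{lemma}\label{lem:test}
Let $0\le u<L$ and $0\le u+s<L$, and consider the two pairs of characters
$$
\big(x_e[u],\,y_e[u+s]\big)\qquad\text{and}\qquad\big(x_e[L+u],\,y_e[L+u+s]\big).
$$
If $\zeta(u,s)$ satisfies $e$, then both pairs consist of equal characters. Otherwise one of the pairs is $(1,0)$.
\end{lemma}
\begin{proof}
Modulo 2, the first pair is $(\phi_S(u),\phi_S(u+s)+b)$ and the second is its complement. Also $\sum_{j\in S}\zeta_j(u,s)=\phi_S(u+s)+\phi_S(u)$. So the characters of each pair are equal exactly when $e$ is satisfied. If they are not equal, the pairs are $(0,1)$ and $(1,0)$ in some order.
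\end{proof}

\section{Reduction}

The reduction has three steps: turning the circuit into a linear game, composing this game with itself, and writing the result as two strings. Let $C$ be the circuit from Lemma~\ref{lem:ip} and let $g$ be its number of gates. Let $k\ge1$ be the number of compositions, which we fix in Section~\ref{sec:analysis}, and put
$$
\alpha=2^m g,\qquad \beta=2^m(g+1),\qquad H=\beta^k .
$$
For an equation $e$, we write $\langle e\rangle$ for $H$ copies of $e$, each wrapped in one-element lists until it has the level required by the context. We use this only when all variables of $e$ have index above that level. Then $\langle e\rangle$ contributes 0 if $e$ holds and $H$ if it does not. We call such an equation \emph{hard}.

\paragraph{Encoding the circuit.}
There is a variable for each input of $C$ and for the output wire of each gate. Call a triple of bits \emph{allowed} for a gate if the third bit is the NAND of the first two. For the output gate of $C$ we also require that the third bit is 1. For each gate and each allowed triple $\tau$ there is a variable $\sigma_\tau$, called a \emph{selector}. Let $h$ be one further variable, the \emph{switch}. A gate with input wires $w_1,w_2$ and output wire $w_3$ has the four \emph{gate equations}
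$$
\sum_\tau\sigma_\tau=h,\qquad \sum_\tau\tau_i\,\sigma_\tau=w_i\quad(i=1,2,3),
$$
where the sums are over the selectors of this gate.

\paragraph{Composing the game.}
We use $k$ layers of variables. In order of decreasing index, layer $\ell$ consists of its own copies of $a_1,r_1,\ldots,a_m,r_m$, of the output wires, and of the selectors, followed by a variable $h_{\ell-1}$. If a layer has $D$ variables, then layer $\ell$ occupies the indices $(\ell-1)D+1,\ldots,\ell D$. One more variable $h_k$ has index $d=kD+1$. Thus $h_\ell=z_{\ell D+1}$ for $0\le\ell\le k$. The gate equations of layer $\ell$ use $h_\ell$ as their switch.

We define games $G_0,\ldots,G_k$, where $G_\ell$ has level $\ell D$ and its only free variable is $h_\ell$. The game $G_0$ is the equation $h_0=0$. For $\ell\ge1$, using the variables of layer $\ell$, let
\begin{align*}
B_\sigma&=\min_{h_{\ell-1}}\big(\langle h_{\ell-1}=\sigma\rangle+G_{\ell-1}\big)\qquad\text{for each selector $\sigma$},\\
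A_{m+1}&=\min_{\text{output wires}}\ \min_{\text{selectors}}\Big(\sum_{\text{gate equations }e}\langle e\rangle+\sum_{\text{selectors }\sigma}B_\sigma\Big),\\
A_i&=\min_{a_i}\Big(\min_{r_i}\big(\langle r_i=0\rangle+A_{i+1}\big)+\min_{r_i}\big(\langle r_i=h_\ell\rangle+A_{i+1}\big)\Big)\qquad(i=m,\ldots,1),
\end{align*}
and let $G_\ell=A_1$. A minimum over several variables stands for nested one-element lists. The final game, of level $d$, is
$$
G=\min_{h_k}\big(\langle h_k=1\rangle+G_k\big).
$$

\paragraph{Writing the strings.}
Take $W$, $R$, $L$, and $\seq(G)=e_1\cdots e_{WL}$ as in Section~\ref{sec:schedules}. Let
$$
x=x_{e_1}\cdots x_{e_{WL}},\qquad y=y_{e_1}\cdots y_{e_{WL}} .
$$
We call the $t$th factor of either product \emph{block $t$}. Put $p=WL$, and let $\pad$ replace each character $c$ by $c\,0^{p-1}$. The reduction outputs SLPs for
$$
X=\pad(x)\qquad\text{and}\qquad Y=\pad(y).
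$$
After padding, changing a character of $x$ still costs one edit, while moving $x$ by one position relative to $y$ costs $p$ edits.

\subsection{Correctness}
We first show that the game has a gap, and then that the edit distance approximates the value of the game from both sides.

\begin{lemma}\label{lem:gap}
In the yes case $\val(G)\le\alpha^k$, and in the no case $\val(G)\ge\beta^k$.
\end{lemma}
\begin{proof}
All equations in $G_\ell$ are homogeneous. So if $h_\ell=0$, setting every variable to zero gives value 0. Let $v_\ell$ be the value of $G_\ell$ when $h_\ell=1$. Then $v_0=1$. We show by induction that $v_\ell\le\alpha^\ell$ in the yes case and $v_\ell\ge\beta^\ell$ in the no case.

Let $h_\ell=1$, and consider choices for the variables of layer $\ell$ that violate no hard equation of this layer. The two members of the list $A_i$ then have $r_i=0$ and $r_i=1$. The $2^m$ unfolded copies of $A_{m+1}$ therefore correspond to the $2^m$ values of $(r_1,\ldots,r_m)$, and $a_i$ is a function of $r_1,\ldots,r_{i-1}$. In other words, the choices of the $a_i$ form a prover strategy. The subgame $B_\sigma$ contributes $v_{\ell-1}$ if $\sigma=1$, and 0 if $\sigma=0$. So each copy of $A_{m+1}$ contributes $v_{\ell-1}$ times the number of selectors that are set to 1.

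By the first gate equation, each gate has an odd number of selectors set. If every gate has exactly one, the other gate equations say that the wires of every gate form an allowed triple. The wires are then a correct computation of $C$ with output 1. Hence at least $g$ selectors are set, and at least $g+2$ if $C$ rejects. Conversely, if $C$ accepts, its computation satisfies all gate equations with exactly $g$ selectors set.

In the yes case some strategy makes $C$ accept for all coins, so $v_\ell\le2^mg\,v_{\ell-1}\le\alpha^\ell$. In the no case consider optimal choices. If they violate a hard equation of layer $\ell$, then $v_\ell\ge H\ge\beta^\ell$. Otherwise $C$ rejects in at least half of the copies, so $v_\ell\ge2^m(g+1)v_{\ell-1}\ge\beta^\ell$.

Finally, $\val(G)=\min\{H,v_k\}$ and $H=\beta^k$.
\end{proof}

\begin{lemma}\label{lem:complete}
$\ed(X,Y)\le L^2\,(2\val(G)+2)$.
\end{lemma}
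\begin{proof}
Take the schedule from Lemma~\ref{lem:schedup} and put $s_t=\sum_jz_j(t)\Delta_j$. For a position $i$ in block $t$ let $s(i)=s_t$. Let $y'$ be the string of length $|y|$ with $y'[i]=y[i+s(i)]$, where $y$ is extended by zeros on the right. We bound the distance from $\pad(y')$ to each of $X$ and $Y$.

The distance to $X$ is at most the Hamming distance of $x$ and $y'$. Each of the $L\cdot\val(G)$ blocks with a violation has at most $2L$ mismatches. Consider a block $t$ without a violation. By Lemma~\ref{lem:round}(b), all but $(2d+2)L/R$ values of $u\in\{0,\ldots,L-1\}$ satisfy both $u+s_t<L$ and $\zeta(u,s_t)=z(t)$. By Lemma~\ref{lem:test}, the block has at most $(4d+4)L/R\le8dL/R$ mismatches. There are $WL$ blocks and $R\ge8dW$, so
$$
\ed(X,\pad(y'))\le2L^2\val(G)+L^2 .
$$

For the distance to $Y$, let $V$ be the total variation of the sequence $0,s_1,\ldots,s_{WL},0$. Lemma~\ref{lem:schedup} gives
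$$
V\le\sum_{j=1}^d\Delta_j\cdot2WR^{d-j}=2dWL/R .
$$
The function $s$ can be built from the zero function as follows: for $c=1,2,\ldots$ in turn, add 1 on each maximal interval on which $s\ge c$. There are $V/2$ such intervals in total. Just before an interval is raised, the current function is constant on it. So the step changes the shifted copy of $y$ by one deletion at the left end of the interval and one insertion at its right end. Hence $V$ insertions and deletions turn $y$ into $y'$, and
$$
\ed(Y,\pad(y'))\le pV\le2dW^2L^2/R\le L^2 .
$$
The triangle inequality gives the lemma.
\end{proof}

\begin{lemma}\label{lem:sound}
$\ed(X,Y)\ge L^2\,\val(G)/(d+3)$.
\end{lemma}
\begin{proof}
Let $E=\ed(X,Y)$ and fix an optimal alignment. All ones of $X$ and $Y$ are at positions divisible by $p$. If the one at position $ip$ of $X$ is matched with position $i'p$ of $Y$, put $s(i)=i'-i$. For every other position $i$ of $x$ put $s(i)=s(i-1)$, where $s(-1)=0$. Let $V=\sum_i|s(i)-s(i-1)|$. We need two facts.

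First, when $s$ changes by $\delta$ at a matched one, the parts of $X$ and $Y$ since the previous matched one (or since the start) differ in length by $p|\delta|$. They contain at least that many unaligned positions. Therefore
\begin{equation}\label{eq:var}
V\le E/p=E/(WL).
\end{equation}
Second, if $x[i]=1$ and $y[i+s(i)]=0$, then position $ip$ of $X$ is not matched. So there are at most $E$ such positions $i$.

Let $s_t$ be the value of $s$ at the first position of block $t$. Choose one $u$ uniformly from $\{0,\ldots,L-1\}$, and consider the schedule $z(t)=\zeta(u,s_t)$. To bound its expected number of violations, we count the pairs $(t,u)$ for which $\zeta(u,s_t)$ violates $e_t$. They are of three kinds.
\begin{itemize}
\item The function $s$ is not constant on block $t$. There are at most $V$ such blocks, giving at most $LV\le E$ pairs by~\eqref{eq:var}.
\item The number $u+s_t$ is outside $\{0,\ldots,L-1\}$. Since $|s_t|\le V$, this gives at most $WL\cdot V\le E$ pairs.
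\item Neither of these holds. By Lemma~\ref{lem:test}, offset $u$ or offset $L+u$ in block $t$ is then a position $i$ with $x[i]=1$ and $y[i+s(i)]=0$. Different pairs give different positions, so there are at most $E$ pairs.
\end{itemize}
The expected number of violations is thus at most $3E/L$.

By Lemma~\ref{lem:round}(a), the expected number of flips of $z_j$ is at most $V/\Delta_j$. Their expected cost is at most $WV\le E/L$. Summing over $j$, the schedule has expected cost at most $(d+3)E/L$. By Lemma~\ref{lem:schedlow} it costs at least $L\cdot\val(G)$ for every $u$, and the lemma follows.
\end{proof}

\subsection{Analysis}\label{sec:analysis}
Let $\lambda=m+g$.

\begin{lemma}\label{lem:size}
The strings $X$ and $Y$ have the same length $N$, with $\log N=O(k^2\lambda^2)$. They have SLPs of total size $n=O(k^3\lambda^3)$ that can be constructed in time polynomial in $k$ and $\lambda$.
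\end{lemma}
\begin{proof}
A gate has at most four selectors, so $D=O(\lambda)$ and $d=O(k\lambda)$. Counting the leaves in the definition of $G_\ell$ gives
$$
W(G_\ell)\le2^m\cdot4g\cdot W(G_{\ell-1})+2^m(8g+2)H .
$$
Since $\log H=O(k\lambda)$, it follows that $\log W$ and $\log R$ are $O(k\lambda)$. Both strings have length $N=WL\cdot2L\cdot p=2W^2R^{3d}$, so $\log N=O(k^2\lambda^2)$.

The game has $O(k\lambda)$ distinct equations, each wrapped at most $d$ times. Each of the games $G_\ell$, $A_i$, and $B_\sigma$ is stored once. So the description of $G$ has $O(k^2\lambda^2)$ nodes and list entries.

To derive $F_S$, start from $F^{(0)}=0$, and for $j=1,\ldots,d$ put
$$
F^{(j)}=\begin{cases}\big(F^{(j-1)}\,\overline{F^{(j-1)}}\big)^{R/2}&\text{if }j\in S,\\[2pt] \big(F^{(j-1)}\big)^{R}&\text{otherwise.}\end{cases}
$$
Because $R$ is even, $F^{(j)}$ lists the first $R^j$ values of $\phi_{S\cap\{1,\ldots,j\}}$. Hence $F^{(d)}=F_S$. Keeping a variable for each $F^{(j)}$ and one for its complement, we use $O(d\log R)$ rules per equation. The definition of $\seq$ uses $O(\log R)$ rules per node and per list entry, as all multiplicities are at most $W\le R$. The padding uses $O(\log p)=O(d\log R)$ rules. The total is $O(k^3\lambda^3)$.
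\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:main}. }
Put $K=4L^2\alpha^k$. In the yes case, Lemmas~\ref{lem:gap} and~\ref{lem:complete} give $\ed(X,Y)\le K$. In the no case, Lemmas~\ref{lem:gap} and~\ref{lem:sound} give
$$
\frac{\ed(X,Y)}{K}\ \ge\ \frac{(1+1/g)^k}{4(d+3)}\ \ge\ \frac{2^{k/\lambda}}{4(d+3)} .
$$
Choose $k=\lambda^c$ for an integer constant $c\ge2$. The logarithm of the right-hand side is at least $\lambda^{c-1}-O(\log\lambda)$. By Lemma~\ref{lem:size}, the reduction runs in polynomial time, $\log N=O(\lambda^{2c+2})$, and $n=O(\lambda^{3c+3})$. Take $c$ so large that
$$
c-1>(2c+2)(1/2-\varepsilon)\qquad\text{and}\qquad c-1>(3c+3)(1/3-\varepsilon).
$$
The gap then exceeds both factors in the theorem once $\lambda$ is larger than some constant, which we can ensure by adding unused gates to $C$.\qed

\subsection{Subsequences}
We now prove Theorem~\ref{thm:subseq}. To test whether $P$ is a subsequence of $T$, it suffices to scan $T$ while keeping a \emph{pointer} to the first unmatched character of $P$, and to advance the pointer whenever that character is read. We let this pointer evaluate a quantified formula.

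\begin{lemma}\label{lem:qss}
It is \PSPACE-hard to decide statements of the form
$$
Q_m\xi_m\cdots Q_1\xi_1:\quad\sum_{j=1}^mw_j\xi_j\equiv b\pmod M,
$$
where $Q_j\in\{\exists,\forall\}$, the $\xi_j$ are bits, and $0\le b,w_j<M$.
\end{lemma}
\begin{proof}
This is the usual reduction to subset sum, applied to a quantified formula in 3-CNF~\cite{sm} with $\kappa$ clauses. Give each clause two new bits, quantified existentially and innermost. Let $d_i\in\{0,\ldots,5\}$ be the sum of these bits and the number of true literals in clause $i$. We can achieve $d_i=3$ exactly when the clause is true. All $d_i$ equal 3 exactly when $\sum_{i=0}^{\kappa-1}6^i(d_i-3)\equiv0\pmod{6^\kappa}$. The left side is an affine function of the bits with integer coefficients.
\end{proof}

\paragraph{Construction.}
Fix such a statement and let $\mu=m+1$. We use the letters $\ta_r$ and $\tb_r$ for $-\mu\le r\le\mu$, and one more letter $\ta_0^*$. Let
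$$
U=\ta_{-\mu}\cdots\ta_\mu\,\tb_{-\mu}\cdots\tb_\mu,
$$
and let $U^*$ be $U$ with $\ta_0$ replaced by $\ta_0^*$. Put $\Pi=U^b\,U^*\,U^{M-b-1}$. For now the pattern is the infinite string $\Pi\Pi\Pi\cdots$. We call its copies of $U$ and $U^*$ \emph{cells} and number them from 0, so cell $i$ is $U^*$ exactly when $i\equiv b\pmod M$. The pointer is \emph{in state $r$ of cell $i$} if it points to the letter $\ta_r$ of that cell. Here and below, $\ta_0^*$ takes the role of $\ta_0$ in a cell $U^*$.

For a nondecreasing map $f$ from $\{-\mu,\ldots,\mu\}$ to itself, define
$$
\omega_r=\ta_r\cdots\ta_\mu\,\tb_{-\mu}\cdots\tb_{f(r)-1},\qquad \omega'_r=\tb_r\cdots\tb_\mu\,\ta_{-\mu}\cdots\ta_{r-1}.
$$
Let $\Omega_f$ be the word $\omega_\mu\omega_{\mu-1}\cdots\omega_{-\mu}\,\omega'_\mu\omega'_{\mu-1}\cdots\omega'_{-\mu}$ with every $\ta_0$ replaced by $\ta_0\ta_0^*$.

\begin{lemma}\label{lem:move}
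Reading $\Omega_f$ moves the pointer from state $r$ of cell $i$ to state $f(r)$ of cell $i+1$.
\end{lemma}
\begin{proof}
The word $\ta_0\ta_0^*$ advances a pointer at $\ta_0$ or $\ta_0^*$ by exactly one position and has no other effect. So we may ignore the difference between $U$ and $U^*$. The words $\omega_{r'}$ with $r'>r$ do not contain $\ta_r$ and leave the pointer in place. The word $\omega_r$ moves it to $\tb_{f(r)}$. The words $\omega_{r'}$ with $r'<r$ do not contain $\tb_{f(r)}$, because $f(r')\le f(r)$. The same argument for the words $\omega'_{r'}$ moves the pointer from $\tb_{f(r)}$ to $\ta_{f(r)}$ in the next cell.
\end{proof}

Let $I=\Omega_{\mathrm{id}}$ and $[f]=\Omega_fI^{M-1}$. The word $[f]$ applies $f$ to the state and advances the pointer by $M$ cells. We use the following nondecreasing maps, for $1\le j\le m$. Each fixes all states that are not mentioned.
\begin{itemize}
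\item $f_0$ maps $0$ to $-1$.
\item If $Q_j=\exists$, then $f_j$ maps $j$ to $j+1$ and maps $-j,\ldots,j-1$ to $0$.
\item If $Q_j=\forall$, then $f_j$ maps $-j$ to $-j-1$ and maps $-j+1,\ldots,j$ to $0$.
\item $f'_j$ maps $0,\ldots,j$ to $j+1$ and maps $-j,\ldots,-1$ to $-j-1$.
\end{itemize}
Define
$$
T_0=\ta_0^*\,[f_0],\qquad T_j=T_{j-1}\,[f_j]\;I^{w_j}\;T_{j-1}\;I^{M-w_j}\,[f'_j].
$$

\paragraph{Analysis.}
Let $\nu_0=M$ and $\nu_j=2\nu_{j-1}+3M$. Let $\Phi_j(i)$ be the statement
$$
Q_j\xi_j\cdots Q_1\xi_1:\quad i+w_1\xi_1+\cdots+w_j\xi_j\equiv b\pmod M .
$$

\begin{lemma}\label{lem:eval}
From any state of cell $i$, reading $T_j$ moves the pointer to a state of cell $i+\nu_j$. It preserves every state $r$ with $|r|\ge j+2$. It maps state $0$ to $j+1$ if $\Phi_j(i)$ is true, and to $-j-1$ otherwise.
\end{lemma}
\begin{proof}
The letter $\ta_0^*$ changes state 0 to state 1 if $i\equiv b\pmod M$, and has no other effect. Together with Lemma~\ref{lem:move} this gives the case $j=0$.

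Let $j\ge1$. The first two claims follow from the induction hypothesis and Lemma~\ref{lem:move}. Start in state 0. The first copy of $T_{j-1}$ leads to state $j$ or $-j$ according to the truth of $\Phi_{j-1}(i)$. If this already determines $\Phi_j(i)$, then $f_j$ leads to the correct state $\pm(j+1)$, and the rest of $T_j$ preserves that state. Otherwise $f_j$ resets the state to 0, and $\Phi_j(i)$ is equivalent to $\Phi_{j-1}(i+w_j)$. As $M$ divides $\nu_{j-1}$, the second copy of $T_{j-1}$ starts in a cell congruent to $i+w_j$. It leads to state $\pm j$ according to that statement, and $f'_j$ turns this into $\pm(j+1)$.
\end{proof}

Now put
$$
T=\ta_{-\mu}\cdots\ta_{-1}\,T_m\qquad\text{and}\qquad P=\Pi^{\nu_m/M}\,\ta_{-\mu}\cdots\ta_{-1}.
$$
The string $P$ is the prefix of the infinite pattern that precedes state 0 of cell $\nu_m$. By Lemma~\ref{lem:eval}, reading $T$ ends in state $\mu$ of that cell if $\Phi_m(0)$ is true, and in state $-\mu$ otherwise. So $P$ is a subsequence of $T$ exactly when the given statement is true. The definitions above directly give SLPs of polynomial size for both strings. It remains to reduce the alphabet.

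\begin{lemma}\label{lem:binary}
Let $P$ and $T$ be nonempty strings over $\{1,\ldots,\eta\}$, let $\Lambda=2|P||T|+1$, and let $\psi$ replace each letter $c$ by the codeword
$$
\psi(c)=\big(0^{\Lambda^{2(\eta-c)}}\,1\big)^{\Lambda^c}.
$$
Then $P$ is a subsequence of $T$ if and only if $\psi(P)$ is a subsequence of $\psi(T)$.
\end{lemma}
\begin{proof}
The forward direction is clear. For the converse, fix an embedding of $\psi(P)$ in $\psi(T)$. The codeword $\psi(c)$ consists of $\Lambda^c$ equal \emph{units}, and it has $\Lambda^c$ ones and $\Lambda^{2\eta-c}$ zeros. Call a unit of a codeword $\psi(c)$ in $\psi(P)$ \emph{good} if it is embedded entirely inside one codeword of $\psi(T)$ for the same letter $c$.

Consider one codeword $\psi(c)$ in $\psi(P)$. At most $|T|$ of its units are spread over more than one codeword of $\psi(T)$. A codeword $\psi(c')$ with $c'<c$ holds at most $\Lambda^{c-1}$ whole units, by counting ones. One with $c'>c$ holds at most $\Lambda^{2c-c'}\le\Lambda^{c-1}$ whole units, by counting zeros. So at most $2|T|\Lambda^{c-1}$ units of this codeword are not good. Since $2|P||T|\Lambda^{c-1}<\Lambda^c$, there is an index $\theta_c$ such that unit number $\theta_c$ is good in every codeword for $c$ in $\psi(P)$.

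Map each letter $c$ of $P$ to the letter of $T$ whose codeword receives its unit number $\theta_c$. This map preserves letters and is nondecreasing. If two positions of $P$ had the same image, they would carry the same letter $c$. One codeword $\psi(c)$ would then receive both chosen units and everything between them, which is at least $\Lambda^c+1$ ones. This is impossible, so the map embeds $P$ in $T$.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:subseq}. }
In our instance $\eta$ and $\log\Lambda$ are polynomial, so the codewords have SLPs of polynomial size. Lemmas~\ref{lem:qss}, \ref{lem:eval}, and~\ref{lem:binary} therefore show that the subsequence problem for binary strings is \PSPACE-hard. A string $P$ is a subsequence of $T$ if and only if $\ed(P,T)\le|T|-|P|$, and also if and only if they have a common subsequence of length $|P|$. So the other two problems are \PSPACE-hard too. Membership in \PSPACE{} was shown in Section~2.2.\qed

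\begin{thebibliography}{99}

\bibitem{abboud}
A.~Abboud, A.~Backurs, K.~Bringmann, and M.~K{\"u}nnemann.
\newblock Fine-grained complexity of analyzing compressed data: Quantifying improvements over decompress-and-solve.
\newblock In {\em Proc. 58th FOCS}, 2017.

\bibitem{ak}
A.~Andoni and R.~Krauthgamer.
\newblock The computational hardness of estimating edit distance.
\newblock {\em SIAM J. Comput.}, 39(6), 2010.

\bibitem{ako}
A.~Andoni, R.~Krauthgamer, and K.~Onak.
\newblock Polylogarithmic approximation for edit distance and the asymmetric query complexity.
\newblock In {\em Proc. 51st FOCS}, 2010.

\bibitem{an}
A.~Andoni and N.~S. Nosatzki.
\newblock Edit distance in near-linear time: It's a constant factor.
\newblock In {\em Proc. 61st FOCS}, 2020.

\bibitem{abss}
S.~Arora, L.~Babai, J.~Stern, and Z.~Sweedyk.
\newblock The hardness of approximate optima in lattices, codes, and systems of linear equations.
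\newblock {\em J. Comput. Syst. Sci.}, 54(2), 1997.

\bibitem{blms}
D.~A.~M. Barrington, C.-J. Lu, P.~B. Miltersen, and S.~Skyum.
\newblock Searching constant width mazes captures the {AC}$^0$ hierarchy.
\newblock In {\em Proc. 15th STACS}, 1998.

\bibitem{bille}
P.~Bille, P.~H. Cording, and I.~L. G{\o}rtz.
\newblock Compact q-gram profiling of compressed strings.
\newblock arXiv:1304.5373, 2013.

\bibitem{chen}
L.~Chen, S.~Goldwasser, K.~Lyu, G.~N. Rothblum, and A.~Rubinstein.
\newblock Fine-grained complexity meets {IP} = {PSPACE}.
\newblock In {\em Proc. 30th SODA}, 2019.

\bibitem{condon}
A.~Condon, J.~Feigenbaum, C.~Lund, and P.~Shor.
\newblock Random debaters and the hardness of approximating stochastic functions.
\newblock {\em SIAM J. Comput.}, 26(2), 1997.

\bibitem{ganesh}
A.~Ganesh, T.~Kociumaka, A.~Lincoln, and B.~Saha.
\newblock How compression and approximation affect efficiency in string distance measures.
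\newblock In {\em Proc. 33rd SODA}, 2022.

\bibitem{gawrychowski}
P.~Gawrychowski.
\newblock Faster algorithm for computing the edit distance between {SLP}-compressed strings.
\newblock In {\em Proc. 19th SPIRE}, 2012.

\bibitem{goto12}
K.~Goto, H.~Bannai, S.~Inenaga, and M.~Takeda.
\newblock Speeding up q-gram mining on grammar-based compressed texts.
\newblock In {\em Proc. 23rd CPM}, 2012.

\bibitem{goto11}
K.~Goto, H.~Bannai, S.~Inenaga, and M.~Takeda.
\newblock Fast q-gram mining on {SLP} compressed strings.
\newblock {\em J. Discrete Algorithms}, 18, 2013.

\bibitem{hermelin}
D.~Hermelin, G.~M. Landau, S.~Landau, and O.~Weimann.
\newblock Unified compression-based acceleration of edit-distance computation.
\newblock {\em Algorithmica}, 65(2), 2013.

\bibitem{lifshits}
Y.~Lifshits.
\newblock Processing compressed texts: A tractability border.
\newblock In {\em Proc. 18th CPM}, 2007.

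\bibitem{ll}
Y.~Lifshits and M.~Lohrey.
\newblock Querying and embedding compressed texts.
\newblock In {\em Proc. 31st MFCS}, 2006.

\bibitem{leaf}
M.~Lohrey.
\newblock Leaf languages and string compression.
\newblock {\em Inf. Comput.}, 209(6), 2011.

\bibitem{survey}
M.~Lohrey.
\newblock Algorithmics on {SLP}-compressed strings: A survey.
\newblock {\em Groups Complex. Cryptol.}, 4(2), 2012.

\bibitem{lfkn}
C.~Lund, L.~Fortnow, H.~Karloff, and N.~Nisan.
\newblock Algebraic methods for interactive proof systems.
\newblock {\em J. ACM}, 39(4), 1992.

\bibitem{shamir}
A.~Shamir.
\newblock {IP} = {PSPACE}.
\newblock {\em J. ACM}, 39(4), 1992.

\bibitem{sm}
L.~J. Stockmeyer and A.~R. Meyer.
\newblock Word problems requiring exponential time.
\newblock In {\em Proc. 5th STOC}, 1973.

\bibitem{ukkonen}
E.~Ukkonen.
\newblock Approximate string-matching with $q$-grams and maximal matches.
\newblock {\em Theoret. Comput. Sci.}, 92(1), 1992.

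\end{thebibliography}

\end{document}
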